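\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\U}{\widetilde}
\newcommand{\Hn}{\mathbb{H}^3}
\newcommand{\V}{\operatorname{Vol}}
\newcommand{\SV}{\operatorname{SimpVol}}
\newcommand{\Hull}{\operatorname{Hull}}
\newcommand{\Nb}{\mathcal{N}}

\begin{document}

\title{Hyperbolic convex cores and the shape of their guts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a convex cocompact hyperbolic $3$-manifold with incompressible boundary. Storm bounded the volume of its convex core from below by the volume of its guts, taken in their metric with geodesic boundary. This paper proves that $N$ contains a copy of these guts, with a bilipschitz constant depending only on the Euler characteristic of the boundary. Apart from Margulis tubes, the rest of the convex core lies uniformly near the convex cores of the boundary subgroups. A similar description follows for every closed Haken hyperbolic $3$-manifold, with a constant depending only on the genus of an incompressible surface. In the acylindrical case the defect in Storm's inequality is computed up to a uniform additive error.
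\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a convex cocompact hyperbolic $3$-manifold, homeomorphic to the interior of a compact oriented manifold $M$ whose boundary is nonempty and incompressible. The \emph{guts} of $M$ are the pared acylindrical components of the complement of its characteristic submanifold. Each gut has a unique hyperbolic metric of finite volume with totally geodesic boundary. Write $Y$ for the disjoint union of these hyperbolic manifolds. Settling a conjecture of Bonahon, Storm \cite{St} proved that the convex core $C_N$ satisfies the sharp inequality
$$\V(C_N)\ \ge\ \V(Y)=\tfrac12\SV(DM).$$
This paper shows that $N$ retains the shape of $Y$, and not only its volume.

Let $Y^0$ be the compact manifold obtained from $Y$ by removing its cusps and the Margulis tubes about closed geodesics of $\partial Y$. (These thin parts cannot persist, since every simple curve on $\partial M$ can be pinched by varying $N$.) Let $p:Q\to N$ be the disjoint union of the covers corresponding to the components of $\partial M$.

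\begin{thm}\label{main}
For every $\chi_0$ there is a constant $K$ with the following property. If $|\chi(\partial M)|\le\chi_0$, then the inclusion of the guts is homotopic to a map $j:Y^0\to N$ such that:
\begin{enumerate}
\item On each gut $L$, the map $j$ lifts to a $K$-bilipschitz embedding into the cover $N_L$ of $N$ with fundamental group $\pi_1(L)$.
\item $j$ is injective on the set of points at distance more than $K$ from $\partial Y^0$.
\item Every point of $C_N$ outside the image of $j$ is within distance $K$ of $p(C_Q)$, or of a Margulis tube whose core has a power homotopic into $\partial M$.
\end{enumerate}
\end{thm}

\noindent(See Propositions \ref{frames} and \ref{pared}, and Section \ref{conclusion}.) The point is that $K$ depends on neither $M$ nor $N$. Already for a boundary of genus two there are infinitely many possible $Y$, with arbitrarily large volume and arbitrarily short geodesics. The components of $Q$ have bilipschitz models whose constants depend only on the genus \cite{BCM}. So, apart from the tubes in (3), the convex core is covered by uniform neighborhoods of pieces of known shape.

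Agol, Storm and Thurston \cite{AST} extended the volume inequality to closed Haken manifolds. The geometric statement extends as well.

\begin{cor}\label{haken}
Let $S$ be a connected two-sided incompressible surface of genus $g$ in a closed oriented hyperbolic $3$-manifold $W$. Let $Y$ be the guts of $W$ cut along $S$, and let $p:Q\to W$ be the cover corresponding to $S$. There is a map $j:Y^0\to W$, homotopic to the inclusion, which satisfies (1) and (3) with $W$ in place of $N$ and $C_N$, and $S$ in place of $\partial M$. The constant $K$ depends only on $g$.
\end{cor}

Thurston proved that the deformation space of an acylindrical manifold is compact, and more generally that ``only windows break'' \cite{Th1,Th3}. For the guts we obtain a uniform version of these theorems.

\begin{cor}\label{lengths}
There is a constant $K=K(\chi_0)$ such that the following holds for every hyperbolic $3$-manifold $N'$ homotopy equivalent to $M$. A closed curve of length $\ell$ in $Y^0$ has translation length at most $K\ell$ in $N'$. If it is a geodesic staying at distance more than $K$ from $\partial Y^0$, its translation length in $N'$ is at least $\ell/K$.
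\end{cor}

When there are no essential annuli, the method also identifies the term missing from the two volume inequalities.

\begin{thm}\label{volume}
There is a constant $K=K(\chi_0)$ such that if $M$ is acylindrical then
$$\bigl|\V(C_N)-\tfrac12\SV(DM)-\V(C_Q)\bigr|\le K.$$
In the setting of Corollary \ref{haken}, if $W$ cut along $S$ is acylindrical, then $|\V(W)-\V(Y)-\V(C_Q)|$ is bounded in terms of $g$.
\end{thm}

\noindent(See Section \ref{volume section}.) All of these constants come from a compactness argument and are not effective.

Let us compare with earlier work. The bounds in Thurston's compactness theorems depend on $M$, as do those in the relative bounded image theorem of Brock--Bromberg--Canary--Minsky \cite{BBCM}. Brock--Minsky--Namazi--Souto \cite{BMNS} construct uniform models for manifolds glued from a fixed finite list of pieces, assuming bounded combinatorics and sufficiently complicated gluing maps. For acylindrical $M$, Kent \cite{Ke} discusses the problem of finding a model whose constant depends only on $\partial M$. Related uniform estimates for skinning maps were proved for wide collars \cite{KM}, along thick rays \cite{BKM}, and for reflection groups \cite{LZ}. The closest result to Theorem \ref{volume} is due to Bridgeman--Brock--Bromberg \cite{BBB2}, who compare the defect in Storm's inequality with a Weil--Petersson distance up to multiplicative constants.

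\subsection{Outline}

Two results from the literature do most of the analytic work. The first extends an unpublished theorem of Tian. Write $\Theta_g=\operatorname{Ric}(g)+2g$.

\begin{thm}[Hamenst\"adt--J\"ackel]\label{HJ}
For all $\iota,\delta>0$ there is an $\varepsilon>0$ with the following property. Let $(W,g)$ be a complete orientable Riemannian $3$-manifold of finite volume. Suppose that the $C^2$ and $L^2$ norms of $\Theta_g$ are at most $\varepsilon$, and that the injectivity radius is at least $\iota$ on the support of $\Theta_g$. Then $W$ has a hyperbolic metric which is $\delta$-close to $g$ in the $C^2$ norm.
\end{thm}

\noindent(This is a special case of \cite[Thm.2]{HJ}. The support of $\Theta_g$ is within a bounded distance of the thick part, so the weighted hypotheses there hold with their parameters $\delta=1/2$, $b=3/2$, $\eta=3$.)

\begin{thm}[McMullen]\label{McM}
Let $(L,\Pi)$ be pared acylindrical. Its skinning map contracts the Teichm\"uller metric by a factor $\lambda<1$ depending only on the topological type of $\partial L-\Pi$.
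\end{thm}

\noindent(See \cite[Thm.6.1]{Mc1}, and \cite[Thm.3.7]{BBB2} for this form of the statement.) We use it through the contraction mapping principle. Suppose that the boundary subgroups of a minimally parabolic geometrically finite structure on $(L,\Pi)$ are $k$-quasiconformally conjugate to Fuchsian groups. Then the structure is $k'$-quasiconformally conjugate to the one with geodesic boundary, where $k'$ depends only on $k$ and $\partial L-\Pi$.

\medskip\noindent\emph{Section \ref{frame section}:} We count how often the convex hulls of subgroups can overlap in $N$. The count shows that the annuli cutting out a gut $L$ have uniformly bounded length in the conformal boundary of $N_L$. After this the rest of $M$ can be forgotten.

\medskip\noindent\emph{Section \ref{exchange section}:} Given a sequence of guts $L_n$, we find one embedded surface in a geometric limit which cuts off $L_n$ for every large $n$. Fix a large $m$, and glue the inside of the $n$th manifold to the outside of the $m$th. By Theorem \ref{HJ} this hardly changes the geometry of $L_n$. The outside is now independent of $n$, which allows Theorem \ref{McM} to compare $L_n$ with its geodesic structure.

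\medskip\noindent\emph{Sections \ref{conclusion} and \ref{volume section}:} The first completes the proofs of Theorem \ref{main} and its corollaries. The second combines the surface of Section \ref{exchange section} with Perelman's scalar curvature inequality to prove Theorem \ref{volume}.

\medskip
Several techniques are borrowed. Area estimates for window frames go back to Thurston \cite{Th3}. Compact cores are embedded in geometric limits in \cite{AC,BBCM}. Gluing along almost isometric collars is used in \cite{NS,BMNS}, and perturbed convex surfaces control conformal boundaries in \cite{Ke,KM}.

\section{Preliminaries}

A constant is \emph{uniform} if it depends only on $\chi_0$ and on any parameters named with it. A \emph{$K$-bilipschitz embedding} is an injective map which changes lengths of paths by a factor of at most $K$. The closed $r$-neighborhood of a set $X$ is $\Nb_rX$.

\subsection{Hyperbolic geometry}\label{geometry}

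Fix a small Margulis constant $\mu$. The thin part consists of the points lying on an essential loop shorter than $\mu$. The \emph{depth} of a point in a tube or cusp is its distance to the thick part. The injectivity radius tends to zero exactly when the depth tends to infinity. We use the following standard facts freely.

A point moved a bounded distance by a nontrivial element is at bounded distance from the axis, tube or cusp of that element. A point moved a bounded distance by two noncommuting elements has bounded depth, and is at bounded distance from the convex hull of the limit set. If several convex sets all meet one of their number, the convex hull of their union lies within a universal distance of the union. A $k$-quasiconformal conjugacy extends to a $k^{3/2}$-bilipschitz diffeomorphism of the quotient manifolds \cite[Cor.B.23]{Mc2}. A complete hyperbolic manifold with locally convex boundary embeds as a convex subset of the complete boundaryless manifold with the same holonomy.

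We also need two kinds of convex surface.

\smallskip\noindent(S1) Let $O\subset\widehat{\mathbb C}$ be open, with Poincar\'e injectivity radius at least $\delta$. For $r\ge1$, nearest point retraction is a homeomorphism from $O$ to $\partial\Nb_r\Hull(\widehat{\mathbb C}-O)$, whose Lipschitz constant depends only on $\delta$ and $r$ \cite{EM,BC}.

\smallskip\noindent(S2) Let $Z$ be a component of the conformal boundary of a quasi-Fuchsian manifold $Q$. The Epstein surface of $e^4$ times the Poincar\'e metric is a smooth embedding $f:Z\to Q$. It bounds a convex set containing $C_Q$, lies within distance $2$ of $C_Q$, and has principal curvatures in $[1/2,2]$. By Nehari's bound on the Schwarzian derivative, the bilipschitz constant of $f$ and all its derivatives have universal bounds. (See \cite[Sec.3]{BBB1}.)

\subsection{Guts}\label{guts}

We follow \cite[Sec.2]{St} for pared manifolds and the characteristic submanifold. Let $(L,\Pi)$ be pared acylindrical and not an interval bundle, with $\Pi$ a union of annuli. We also write $\Pi$ for their core curves. Let $Y(L,\Pi)$ be the convex core of the structure with geodesic boundary, and define $Y^0(L,\Pi)$ as in the introduction. The domain of discontinuity of this structure is a union of round discs. Hence distinct boundary subgroups intersect trivially or in the cyclic group of a curve of $\Pi$. Adding to $\Pi$ a multicurve of nonperipheral curves of $\partial L-\Pi$ gives another pared acylindrical manifold.

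Now let $(L,\Pi)$ be a gut of $M$, so that $\Pi$ is its frontier. Write $N=\Hn/\Gamma$, and identify $\U M$ with the union of $\Hn$ and the domain of discontinuity. A \emph{disc} is a component $D$ of this domain, and $G_D$ is its stabilizer. Let $\U L$ be a lift of $L$. Its stabilizer $H$ is convex cocompact, with limit set $\Lambda_H$ and domain of discontinuity $\Omega_H$. The compact manifold $(\Hn\cup\Omega_H)/H$ is $L$ with a collar attached along $\Pi$.

A \emph{frame} of $\U L$ is a lift of a component of $\Pi$. It is a strip joining two distinct discs. We use the same letter $c$ for a frame and for a generator of its stabilizer. A disc $D$ is \emph{adjacent} to $\U L$ if it meets $\U L$. In that case $G_D\cap H$ is the fundamental group of a component of $\partial L-\Pi$, and $\Lambda_H\cap\partial D$ is its limit set. A frame ending on $D$ cuts it into a \emph{near} side, which contains $D\cap\U L$, and a \emph{far} side. The characteristic submanifold theory \cite{JS,Joh} gives the following.

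\smallskip\noindent(G1) Distinct frames of $\U L$ do not commute, and do not join the same pair of discs. Let $D\ne D'$ be adjacent to $\U L$. Then $G_D\cap G_{D'}$ is trivial unless they are joined by a frame $c$ of $\U L$. In that case it is the fundamental group of an essential subsurface of $\partial M$, possibly an annulus, which lies on the far side of $c$ and has $c$ as a boundary curve.

\smallskip\noindent(G2) The stabilizers of two distinct lifts of guts intersect trivially, or in the group generated by a frame of each.

\begin{lem}\label{connected}
Let $X$ be empty or the pair of fixed points of a frame of $\U L$. If $\Lambda_H-X$ is partitioned into two nonempty relatively closed sets, then some frame of $\U L$ has one fixed point in each.
\end{lem}

\begin{proof}
By Floyd's theorem \cite{Fl}, identifying the two fixed points of every frame turns $\Lambda_H$ into the limit set of the geodesic structure. This limit set is the complement of a union of disjoint open round discs. It stays connected when a point is removed. To see this, send the point to infinity, join two other points by a segment, and replace each chord of a disc by the shorter boundary arc. A partition separating no frame would contradict this.
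\end{proof}

\subsection{Drilling}\label{drilling}

Consider a Margulis tube with core length $\ell$ and radius $R$. Its metric is $dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,dz^2$. Fix $h\ge1$. On the shell $R-h\le r\le R-h+1$, use a fixed cutoff function to interpolate to
$$dr^2+\tfrac14e^{2r}(d\theta^2+dz^2),$$
and use the latter metric for $-\infty<r\le R-h$. This replaces the core by a rank two cusp. We call the result the \emph{drilled metric}.

At any fixed depth the two metrics differ by $O(e^{-2R})$, with all derivatives. The tensor $\Theta$ is supported in the shell, which has volume $O(\ell e^{2R})$ and injectivity radius bounded below in terms of $h$. So the $C^2$, $L^2$ and $L^1$ norms of $\Theta$ tend to zero with $\ell$. The volume of any radial sector of the tube changes by $O(\ell)$.

Two theorems will also be used.

\smallskip\noindent(D1) If a geodesic link in a convex cocompact manifold has sufficiently small total length, its complement has a geometrically finite structure whose only cusps are rank two cusps along the link. The complement of these cusps is $2$-bilipschitz to the complement of the Margulis tubes of the link. The length threshold does not depend on the manifold \cite[Sec.6]{BB}.

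\smallskip\noindent(D2) Fill a bounded number of cusps in a sequence of finite volume hyperbolic manifolds, along slopes whose normalized lengths tend to infinity. Then the lengths of the core geodesics tend to zero \cite{HK}.

\subsection{Finite volume quotients}

\begin{lem}\label{brooks}
Let $N$ be geometrically finite, with nonempty compact conformal boundary. After an arbitrarily small quasiconformal deformation of $N$, the following holds. For every $r$ there is a covering $N\to W$ of an orientable finite volume manifold which embeds $\Nb_rC_N$, and for which $\pi_1(N)$ is a retract of $\pi_1(W)$.
\end{lem}

\begin{proof}
By Brooks' theorem \cite{Br} (see also \cite[Sec.2]{FPS}), after a small deformation the conformal boundary has a circle packing with triangular interstices. Remove the half-spaces over these circles and over the dual circles. What remains has finite volume, and its boundary consists of two families of geodesic faces meeting at right angles. Double along one family and then along the other. This gives a finite volume manifold $W_0$ covered by $N$, and folding gives the retraction.

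The retraction shows that distinct cusps of $N$ cover distinct cusps of $W_0$ with degree one. So only a compact set remains to be embedded. A retract of a residually finite group is separable. By Scott's criterion \cite{Sc}, the compact set embeds in a finite cover $W$ of $W_0$ which is still covered by $N$. The retraction restricts to $\pi_1(W)$.
\end{proof}

\subsection{Least area surfaces}\label{least area}

We recall the results of Freedman--Hass--Scott \cite{FHS}. They concern $\pi_1$-injective maps of closed orientable surfaces of positive genus into an orientable irreducible Riemannian $3$-manifold. If the manifold is compact with convex boundary, each homotopy class contains a least area immersion. A least area map homotopic to an embedding is an embedding, or double covers a one-sided surface. Two least area maps which can be homotoped apart have disjoint or equal images. The lifts of a least area map to the universal cover are embedded planes. Compact pieces of these planes, and of their quotients by cyclic subgroups of their stabilizers, minimize area in their homotopy class rel boundary.

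\section{Bounding the frames}\label{frame section}

Let $M$ and $N$ be as in Theorem \ref{main}, and let $(L,\Pi)$ be a gut. This section proves the following.

\begin{prop}\label{frames}
The curves $\Pi$ have uniformly bounded length in the conformal boundary of $N_L$.
\end{prop}

They can be arbitrarily long in the conformal boundary of $N$, so passing to the cover is essential.

Let $(\mathcal K,J)$ denote either $(\Hull(\overline D),G_D)$ for a disc $D$, or $(\Hull(\Lambda_H),H)$. In the second case we assume for now that the injectivity radius of $\Omega_H$ has a uniform lower bound. Lemma \ref{necks} will verify this using only the first case.

\begin{lem}\label{multiplicity}
Fix $r\ge1$. The surface $\partial\Nb_r\mathcal K/J$ has uniformly bounded area. Moreover:
\begin{enumerate}
\item There is a uniform $h_0$ such that if $\Nb_r\mathcal K$ meets a lifted Margulis tube $T$ of $N$ at depth at least $h_0$, then $J$ contains a nontrivial element stabilizing $T$.
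\item For each $h$ there is a uniform $w$ such that a point of depth at most $h$ lies in $\gamma\Nb_r\mathcal K$ for at most $w$ cosets $\gamma J\in\Gamma/J$.
\end{enumerate}
\end{lem}

\begin{proof}
By (S1), the surface is a uniformly Lipschitz image of a closed hyperbolic surface of bounded area. Short curves on the latter are essential in $N$. Each of its points is at bounded distance from such a short loop, or lies on a component of bounded diameter. Hence every point of $\partial\Nb_r\mathcal K$ is moved a bounded distance by a nontrivial element of $J$. Let $h_0$ exceed this bound.

Let $T'\subset T$ be the set of points of depth at least $h_0$. If $T'$ meets $\partial\Nb_r\mathcal K$, the element just found stabilizes $T$. Otherwise $T'\subset\Nb_r\mathcal K$, so the endpoints of the axis of $T$ lie in the limit set of $J$. Since $J$ is convex cocompact, it contains a power of the core of $T$. This proves (1).

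For (2), let $m(y)$ count the cosets for which $y\in\gamma\Nb_{r+1}\mathcal K$. This is a function on $N$ whose total variation is at most the area of $\partial\Nb_{r+1}\mathcal K/J$. Far out in the ends, $m\le1$. The set of points of depth at most $h$ is connected, and has injectivity radius greater than some $\varepsilon=\varepsilon(h)<1$.

Suppose a point of this set lies in $k$ translates of $\Nb_r\mathcal K$. Then $m\ge k$ on the $\varepsilon$-ball about it. Slide the ball out an end, keeping its center at depth at most $h$. For $2\le i\le k$, the set $\{m\ge i\}$ fills exactly half of the ball at some moment. By the relative isoperimetric inequality its perimeter is at least a constant times $\varepsilon^2$. The sum of these perimeters is at most the total variation of $m$, which bounds $k$.
\end{proof}

Fix a disc $D$ adjacent to $\U L$. Give $D^*=\widehat{\mathbb C}-\overline D$ its Poincar\'e metric. Every other disc lies in $D^*$.

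\begin{lem}\label{area}
Let $(E,J)$ be $(D',G_{D'})$ for another disc $D'$ adjacent to $\U L$, or $(\Lambda_H\cap D^*,H)$. Put $P=G_D\cap J$. Then $\Nb_1E/P\subset D^*/P$ has uniformly bounded area.
\end{lem}

\begin{proof}
This is clear if $E$ has diameter at most $1$, so assume otherwise. Let $\mathcal K$ be the convex set associated to $J$, and let $\nu:D^*\to\partial\Nb_1\Hull(\overline D)$ be the retraction.

Put $\infty$ on $\partial D$, and let $d$ be the Euclidean distance from $z\in E$ to $\partial D$. The point $\nu(z)$ is within a universal distance of the point at height $d$ above $z$. By Koebe's theorem, the ideal boundary of $\mathcal K$ contains a point whose Euclidean distance from $z$ is at least a universal multiple of $d$. The geodesic from $z$ to this point passes near $\nu(z)$. Since $\nu$ is Lipschitz, it follows that $\nu(\Nb_1E)\subset\Nb_r\mathcal K$ for a universal $r$.

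Choose a large uniform $h$. Distinct cosets in $G_D/P$ give distinct cosets in $\Gamma/J$. So by Lemma \ref{multiplicity}(2), the projection $\Nb_1E/P\to D^*/G_D$ is at most $w$-to-one at points $z$ for which $\nu(z)$ has depth at most $h$. These points contribute area at most $2\pi\chi_0w$.

Suppose instead that $\nu(z)$ has depth more than $h$ in a tube $T$. Some nontrivial $g\in G_D$ moves $z$ a bounded distance, so $g$ stabilizes $T$. By Lemma \ref{multiplicity}(1), a nontrivial power of $g$ lies in $J$, and hence in $P$. The group $P$ is the fundamental group of a subsurface, so $g\in P$. Thus $z$ projects to a point of $D^*/P$ with bounded injectivity radius. The set of such points has bounded area, because the convex core of $D^*/P$ has bounded area and each of its boundedly many funnels contributes a bounded amount.
\end{proof}

\begin{lem}\label{necks}
A frame $c$ of $\U L$ ending on $D$ has uniformly bounded translation length in $D^*$, and hence in $\Hn$. The injectivity radius of $\Omega_H$ has a uniform positive lower bound.
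\end{lem}

\begin{proof}
Let $c$ join $D$ to $D'$, and put $P=G_D\cap G_{D'}$. By Lemma \ref{area} and the coarea formula, there is an $s<1$ for which $\Nb_sD'/P$ has boundary of bounded length. This set is connected and carries the fundamental group of $D^*/P$. It is bounded, by the area estimate. By (G1), $c$ bounds a funnel of $D^*/P$. The boundary curve facing that funnel is homotopic to $c$. This bounds the length of $c$ in $D^*$, and (S1) bounds it in $\Hn$.

Suppose $\Omega_H$ has a very short closed geodesic. After a M\"obius transformation, $\Lambda_H$ is separated by an annulus $\{1/R<|z|<R\}$ with $R$ very large. Two applications of Lemma \ref{connected} give distinct frames $c_1,c_2$, each with one fixed point on either side. Replace them by powers whose translation lengths are bounded and at least $1$. They are then close to bounded diagonal matrices. So their commutator, and its conjugates by $c_1$ and $c_2$, are close to the identity. By the Margulis lemma these three elements commute. The commutator is nontrivial by (G1), so $c_1$ and $c_2$ both preserve its axis. This contradicts (G1).
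\end{proof}

Lemmas \ref{multiplicity} and \ref{area} are now available for $H$.

\begin{proof}[Proof of Prop.\ref{frames}]
Let the frame $c$ join $D$ to $D'$, and let $\ell$ be its translation length in $D^*$. Let $\mathcal H\subset D^*$ be the half-plane on the far side of its axis, and let $t$ denote distance from the axis in $\mathcal H$. The arc of $\partial D$ bounding $\mathcal H$ meets $\Lambda_H$ only in the fixed points of $c$. The quotient $\mathcal H/\langle c\rangle$ is a funnel of $D^*/(G_D\cap H)$.

Let $t_0\ge1$ be least such that $\ell\cosh t_0\ge1$. Unit balls in the funnel centered beyond $t_0$ have definite area. By Lemma \ref{area}, $\Lambda_H$ meets only boundedly many of the bands $\{t_0+k\le t\le t_0+k+1\}$, $k\ge0$. So for any $T$ there is a band $\{t_1\le t\le t_1+T\}$ disjoint from $\Lambda_H$, with $t_1-t_0$ bounded in terms of $T$ and $\chi_0$.

\smallskip\noindent\emph{Claim: For a uniform choice of $T$, the set $\Lambda_H\cap\{t\ge t_1\}$ is empty.}\smallskip

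This set is open and closed in $\Lambda_H$ minus the fixed points of $c$. If it is nonempty, Lemma \ref{connected} gives a frame $c_1\ne c$ with exactly one fixed point in it. By (G1), $c_1$ ends on a disc $D''$ other than $D$ and $D'$. Both fixed points of $c_1$ lie in the closure of $D''$, so $D''$ crosses the band. Hence $\mathcal H\cap\Nb_1D''$ has area at least a constant times $T$.

On the other hand $\mathcal H$ embeds in $D^*/P''$, where $P''=G_D\cap G_{D''}$. This is clear if $P''$ is trivial. Otherwise $D''$ is joined to $D$ by a frame $c_2\ne c$. By (G1), the near half-plane of $c_2$ is precisely invariant under $\langle c_2\rangle$ in $P''$. It contains the half-planes $c_2^k\mathcal H$, which are pairwise disjoint. So for $T$ large we contradict Lemma \ref{area}. This proves the claim.

The sector $\{t>t_1\}$ therefore lies in $\Omega_H$. Its quotient by $c$ has modulus comparable to $1/(\ell\cosh t_1)$, which is uniformly bounded below. By the Schwarz lemma its core has bounded length in $\Omega_H/H$. Finally, the union of the sector, the open arc of $\partial D$ bounding it, and $D$ is a $c$-invariant topological disc in $\Omega_H$. So this core is homotopic in $\Omega_H/H$ to the curve in which the frame meets $D$.
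\end{proof}

\section{Exchanging exteriors}\label{exchange section}

In this section $L$ may have compressible boundary. We prove the following.

\begin{prop}\label{pared}
Let $(L,\Pi)$ be as at the start of Section \ref{guts}, with $|\chi(\partial L)|\le\chi_0$. Let $N$ be a convex cocompact structure on the interior of $L$, in whose conformal boundary $\Pi$ has length at most $\ell$. Then there is a $K(\chi_0,\ell)$-bilipschitz embedding $Y^0(L,\Pi)\to N$ in the homotopy class of the identity.
\end{prop}

\subsection{Drilling the frames}

Push the curves $\Pi$ into a level surface of a collar of $\partial L$, and delete them to obtain $L^\circ$. What is left of the level surface is a properly embedded surface $F\subset L^\circ$. It separates an \emph{inner} copy of $L$ from a product. On either side, distinct lifts of components of $F$ have stabilizers meeting at most in a peripheral cyclic group. The action on the tree dual to $F$ then gives:

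\smallskip\noindent$(\dagger)$ In $\pi_1(L^\circ)$, the stabilizers of distinct lifts of components of $F$ intersect trivially, or in a cyclic group peripheral in both. No nonperipheral curve of $F$ is homotopic into a torus about a deleted curve.

\begin{prop}\label{cusped}
Let $N$ be a geometrically finite structure on the interior of $L^\circ$, whose only cusps are at the deleted curves. There is a uniformly bilipschitz embedding $Y^0(L,\Pi)\to N$, homotopic to the inclusion of the inner copy of $L$, whose image has uniformly bounded depth in the cusps.
\end{prop}

\begin{proof}[Proof of Prop.\ref{pared}, assuming Prop.\ref{cusped}]
Stretch the standard collars of $\Pi$ in the conformal boundary. This makes $\Pi$ shorter than any prescribed constant, at the cost of a bounded bilipschitz change in $N$. Every compressible curve crosses $\Pi$, so (S1) applies uniformly. It carries $\Pi$ to short simple curves on $\partial\Nb_1C_N$. Each of them lies in the Margulis tube about its geodesic representative.

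A ray perpendicular to the core leaves $\Nb_1C_N$ at most once. So radial projection embeds the curve in the boundary of the tube, where it is a longitude. The geodesics therefore form a link isotopic to $\Pi$, whose complement is the interior of $L^\circ$. Drill this link by (D1) and apply Proposition \ref{cusped}. A bounded compression in the direction of depth pushes the image out of the cusps, and (D1) carries it back to $N$.
\end{proof}

It remains to prove Proposition \ref{cusped}. Take any sequence $(L_n,\Pi_n,N_n)$ satisfying its hypotheses. It suffices to construct the embeddings along a subsequence, with constants independent of $n$. For the rest of the section, ``bounded'' and ``uniform'' have this meaning, and we pass to subsequences freely. We may assume that each $N_n$ satisfies the conclusion of Lemma \ref{brooks}, and that the oriented pairs $(\partial L_n,\Pi_n)$ are all homeomorphic.

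\subsection{A geometric limit}

Let $p_n:Q_n\to N_n$ be the union of the covers corresponding to the components of $F$. Finitely generated subgroups of a geometrically finite group of infinite covolume are geometrically finite. So by $(\dagger)$ these covers are quasi-Fuchsian. Let $Z_n$ be their conformal boundary on the inner side of $F$, and let $f_n:Z_n\to Q_n$ be the surface of (S2).

Choose identifications $Z_n\cong F$ and a multicurve $\alpha\subset F$ so that the length of $\alpha$ tends to zero, and the Poincar\'e metrics converge smoothly on $F'=F-\alpha$ to a complete metric of finite area. Put $\beta=\Pi\cup\alpha$. By $(\dagger)$, the components of $\alpha$ are homotopic to distinct primitive closed geodesics of $N_n$. Their union $\alpha_n^*$ has length tending to zero, and their Margulis tubes lift isometrically to $Q_n$.

Choose a point in each component of $F'$, and use their images as basepoints in $N_n$. Each lies on two noncommuting loops of bounded length, and so has bounded depth. Let $N_\infty$ be a geometric limit, with one component for each class of basepoints staying at bounded distance from each other. Let $\varphi_n$ be the asymptotically isometric embeddings of larger and larger compact subsets of $N_\infty$ into $N_n$.

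The maps $p_nf_n$ converge smoothly to a proper immersion $f:F'\to N_\infty$, with principal curvatures in $[1/2,2]$. It is the Epstein surface of a limiting univalent developing map. In suitable coordinates at an end of $F'$, that map commutes with $z\mapsto z+1$, and so equals $z+O(e^{-2\pi\operatorname{Im}z})$. Thus each end of $f$ goes out a cusp, asymptotic to a surface equidistant from a vertical plane.

Fix a large $h$. Let $V_n\subset N_n$ be the set of points of depth at least $h$ in the cusps and in the tubes about $\alpha_n^*$. These sets converge to a union $V$ of cusp neighborhoods in $N_\infty$. For $h$ large, $f$ is transverse to $\partial V$, and $f^{-1}(V)$ consists of one annulus for each end of $F'$. Let $F_0$ be the compact surface left after removing these annuli, and put $N_\infty^0=N_\infty-\operatorname{int}V$. For large $n$, the preimage of $V_n$ under $p_nf_n$ likewise consists of the ends of $F$ and one collar about each component of $\alpha$. Indeed, away from a large compact subset of $F'$ every point lies on a very short loop homotopic into $\beta$.

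\subsection{Embedding the limiting surface}

The next lemma is where $(\dagger)$ is essential. The homotopy must take place in the limit, since a homotopy in $N_n$ could have unbounded length.

\begin{lem}\label{embed}
The map $f:(F_0,\partial F_0)\to(N_\infty^0,\partial V)$ is homotopic, as a map of pairs, to an embedding.
\end{lem}

\begin{proof}
Choose a compact irreducible neighborhood $B$ of $f(F_0)$ in $N_\infty^0$, such that $A=B\cap\partial V$ is a union of essential annuli and tori. Take it so large that the following holds in its universal cover $\U B$.

\smallskip\noindent$(*)$ If two lifts of components of $f|_{F_0}$ meet, and their stabilizers share a nontrivial element peripheral in both, then they end on a common component of the preimage of $A$.\smallskip

This is possible because, up to deck transformations, only finitely many pairs of lifts meet. For a pair as in $(*)$, the corresponding lifts to $\Hn$ end on the same horosphere. We include in $A$ a horospherical arc joining them, and in $B$ a null-homotopy of the resulting loop.

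Fix one large $n$. After a small perturbation of $\varphi_n$, regard $B$ as a subset of $N_n-\operatorname{int}V_n$ with $A\subset\partial V_n$. Put $\widehat B=p_n^{-1}(B)$. Then $f|_{F_0}$ lifts to $\widehat B$, where it is homotopic as a map of pairs to an embedding, namely a restriction of $f_n$.

Double $B$ along $A$, $\widehat B$ along the preimage of $A$, and $F_0$ along its boundary. Distinct boundary lines of a lift of $F_0$ have noncommuting stabilizers, and so lie on different lifts of $A$. Hence the doubled map $Df$ is $\pi_1$-injective. Give $DB$ a metric with convex boundary which is invariant under the reflection. Let $u$ be a least area map homotopic to $Df$. (For a closed component of $F_0$, use a least area map in $B$ and its mirror image.)

The lift $\widehat u$ of $u$ to $D\widehat B$ has least area and is homotopic to an embedding. So it is an embedding, by Section \ref{least area}. The exceptional cases there do not occur, because the groups of the components of $F_0$ are self-normalizing and pairwise nonconjugate in $Q_n$.

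A component of $\widehat u$ coming from a surface with boundary meets the mirror. It therefore meets its own reflection, and so equals it. Its half in $\widehat B$ is then an essential surface, since the double is incompressible. The trees dual to the lifts of its mirror curves, and to the lifts of $\partial F_0$, both embed as the minimal invariant subtree in the tree dual to the mirror. So they have the same vertex and edge groups. It follows that the half of $u$ in $B$ is homotopic to $f|_{F_0}$ as a map of pairs. We finish by showing that $u$ is an embedding.

Suppose not. Then two of its lifts $P,P'$ to the universal cover of $DB$ meet, at a point of some copy of $\U B$. Because $\widehat u$ is an embedding, their pieces in $\U B$ belong to different lifts of $F$ in the universal cover of $N_n$. By $(\dagger)$, the common stabilizer of these pieces is trivial or generated by a peripheral element $c$. In particular they end on at most one common lift of $A$. So $P$ and $P'$ visit at most two common copies of $\U B$, and their common stabilizer is that of the pieces. The set $P\cap P'$ is compact modulo this group.

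The planes cannot share a circle, since exchanging the discs it bounds and rounding the corner would decrease area. Two distinct minimal surfaces intersect in a graph whose vertices have valence at least four. Hence the common stabilizer is nontrivial, and the annuli $P/\langle c\rangle$ and $P'/\langle c\rangle$ meet transversely in essential circles. Two such circles would allow an exchange of annuli. So there is exactly one, and the ends of $P'/\langle c\rangle$ lie on opposite sides of $P/\langle c\rangle$.

These ends diverge from $P/\langle c\rangle$, so no bounded homotopy can separate the two annuli. Thus the corresponding lifts of $Df$ also meet. By $(*)$, $P$ and $P'$ cross a common lift of $A$. Reflection in that lift commutes with $c$ and preserves both planes. It exchanges the ends of $P'/\langle c\rangle$ and preserves the sides of $P/\langle c\rangle$. This is a contradiction.
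\end{proof}

Isotope the embedding so that its boundary curves are Euclidean geodesics in $\partial V$, and continue it by vertical totally geodesic annuli. This gives a smooth proper embedding $e:F'\to N_\infty$. Fix a collar $\mathcal C$ of its image which meets $V$ in vertical slabs.

Give $N_n-\alpha_n^*$ the drilled metric $g_n$ of Section \ref{drilling}, with our choice of $h$. These manifolds also converge to $N_\infty$, and now $V_n$ consists of cusps. Each end of $F'$ has parabolic holonomy both there and in the limit. So after a perturbation tending to zero, we may assume that $\varphi_n$ embeds all of $\mathcal C$ and is an isometry on $\mathcal C$ beyond depth $h+1$. Put $F_n=\varphi_ne(F')$.

\begin{lem}\label{inside}
For large $n$, the surface $F_n$ cuts off from $N_n-\alpha_n^*$ a submanifold $I_n$ homeomorphic to $L_n-\beta$, homotopic in $N_n$ to the inner copy of $L_n$. For each component of $\alpha$, the width of the corresponding annulus of $I_n\cap\partial V_n$ tends to infinity.
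\end{lem}

\begin{proof}
In each tube, $F_n$ consists of two annuli running from longitudes to the core. So $F_n\cup\alpha_n^*$ is an embedded copy of $F$ in $N_n$. The homotopy of Lemma \ref{embed} extends over the tubes, after reparametrizing by Dehn twists about $\alpha$. Hence this surface is properly homotopic to $p_nf_n$, and therefore to the level surface. By Waldhausen's theorem \cite{Wa} they are isotopic. This gives $I_n$.

For the second statement work in $Q_n$. Let $T$ be the lift of the tube of $V_n$ about a component $a$ of $\alpha$. The surface $f_n(F)$ cuts $\partial T$ into two annuli. Let $A_n$ be the one on its inner side. Nearest point retraction takes an arc crossing $A_n$ to a path in $f_n(F)$ which is no longer, and which is homotopic rel endpoints to an arc crossing the collar of $a$. The width of this collar tends to infinity, so the width of $A_n$ does too.

The homotopy from $f_n(F)$ to the lift of $F_n\cup\alpha_n^*$ meets $\partial T$ only within a bounded distance of $\partial A_n$. A point which it misses lies on the same side of both surfaces. So $I_n$ contains all of $A_n$ except a bounded neighborhood of its boundary.
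\end{proof}

The side of $F_n$ on which $I_n$ lies is determined by the orientations. Consequently $e(F')$ divides $N_\infty$ into an inner and an outer part, in a way which does not depend on $n$.

\subsection{The exchange}

Use Lemma \ref{brooks} to embed a large neighborhood of $C_{N_n}$ in a finite volume manifold $W_n$. Choose it to contain the unit neighborhoods of $I_n$, of the tubes about $\alpha_n^*$, and of the image of $\varphi_n$. Let $E_n$ be the closure of the complement of $I_n$ in $W_n-\alpha_n^*$, with the drilled metric.

For $n\ge m$, glue $I_n$ to $E_m$ by $\varphi_m\varphi_n^{-1}$, to form
$$W_{n,m}=I_n\cup E_m.$$
On $\mathcal C$, interpolate between $\varphi_n^*g_n$ and $\varphi_m^*g_m$ with a fixed cutoff function. These metrics agree outside a fixed compact set. So at each curve of $\beta$, a sector of a cusp of $I_n$ is glued isometrically to a sector of a cusp of $E_m$. The gluing preserves the horospherical length of that curve, so the two sectors form a complete rank two cusp. Thus $W_{n,m}$ is complete and has finite volume.

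\begin{lem}\label{exchange}
Fix $m$ sufficiently large. For all $n\ge m$, the manifold $W_{n,m}$ has a hyperbolic metric which is $2$-bilipschitz to the glued metric. The covers corresponding to the components of $F'$ are quasi-Fuchsian. As $n$ varies, these covers are uniformly bilipschitz to one another, by maps which are the identity on $F'$.
\end{lem}

\begin{proof}
The tensor $\Theta$ of the glued metric is supported in a fixed compact part of $\mathcal C$ and in the drilling shells. The injectivity radius is bounded below there. The $C^2$ and $L^2$ norms of $\Theta$ tend to zero as $m\to\infty$, uniformly in $n\ge m$. So Theorem \ref{HJ} gives hyperbolic metrics whose $C^2$ distance from the glued metrics tends to zero. Using $\varphi_n$ on the inner part of $N_\infty$ and $\varphi_m$ on the outer part, we see that $W_{n,m}$ converges geometrically to $N_\infty$ as $m\to\infty$.

Consider the covers of $N_\infty$ corresponding to the components of $F'$. Both $e$ and $f$ lift to embeddings, at bounded distance from each other. Push $f$ a fixed distance along its normals, away from its convex side, until it lies strictly on the inner side of $e$. Its principal curvatures remain in $[1/2,2]$. Let $U\cong F'\times[0,1]$ be the region between $e$ and this surface. It is the union of a compact set and finitely many wedges in rank one cusps.

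For large $m$ there is an almost isometric immersion $U\to W_{n,m}$ taking $e(F')$ to $\partial E_m$. On the compact part it comes from geometric convergence. On the wedges it is the local isometry extending the one already chosen on the ends of $\mathcal C$. The two maps are close on a fixed compact overlap, where we interpolate.

Glue $U$ to $E_m$ along $F'$, and pull back the hyperbolic metric by the resulting immersion $E_m\cup U\to W_{n,m}$. Fix $m$ so large that, for every $n\ge m$, the boundary has principal curvatures in $[1/3,3]$. Then $E_m\cup U$ is a complete hyperbolic manifold of finite volume with convex boundary. So each of its components is a convex subset of the corresponding cover of $W_{n,m}$. In normal coordinates, the rest of that cover is uniformly bilipschitz to $dt^2+e^{2t}g_\partial$, where $g_\partial$ is a fixed metric on the boundary. The manifold $E_m\cup U$ does not depend on $n$, and its metrics vary by a bounded factor. Hence these covers are uniformly bilipschitz to one another. The same then holds for their covers corresponding to the components of $F'$.

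The groups of the components of $F'$ are geometrically finite, being finitely generated subgroups of geometrically finite groups of infinite covolume. It remains to exclude accidental parabolics. Such a curve would be homotopic in $E_m$ into a cusp. In $W_m$ it would then be parabolic, or conjugate to a power of a component of $\alpha$. Since $\pi_1(N_m)$ is a retract of $\pi_1(W_m)$, the same would hold in $N_m$. By $(\dagger)$ the curve would be peripheral in $F'$.
\end{proof}

\subsection{Returning to the geodesic structure}\label{return}

Keep $m$ fixed. The surface $F'$ is incompressible in $W_{n,m}$, so $I_n$ is $\pi_1$-injective. Let $N_n'$ be the corresponding cover of the hyperbolic manifold $W_{n,m}$. It is the union of $I_n$ and the outer halves of the quasi-Fuchsian manifolds of Lemma \ref{exchange}. So it is a minimally parabolic geometrically finite structure on $(L_n,\beta)$, whose boundary subgroups are uniformly quasiconformally conjugate to Fuchsian groups. Let $N_n^g$ be the structure on $(L_n,\beta)$ with convex core $Y(L_n,\beta)$. Theorem \ref{McM} gives uniformly bilipschitz diffeomorphisms
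$$\psi_n:N_n^g\longrightarrow N_n'.$$
The curves $\alpha$ were chosen using $N_n$, so we must still relate them to $Y(L_n,\Pi)$.

\begin{lem}\label{short}
The length of $\alpha$ in $\partial Y(L_n,\Pi)$ tends to zero.
\end{lem}

\begin{proof}
Let $a$ be a component of $\alpha$. Lift its annulus in $I_n\cap\partial V_n$ to a strip in the universal cover of $W_{n,m}$, and choose points $x^\pm$ on the two sides of the strip. The glued metric is negatively curved, and the strip lies on the boundary of a convex horoball. So by Lemma \ref{inside}, the distance between the orbits $\langle a\rangle x^+$ and $\langle a\rangle x^-$ tends to infinity.

Each of $x^\pm$ is at bounded distance from the convex hull of the adjacent boundary subgroup, and is moved by $a$ an amount bounded above and below. These properties are preserved by $\psi_n^{-1}$. So the images of $x^\pm$ lie at bounded distance from the two boundary horocycles of the cusp annulus of $a$ in $Y(L_n,\beta)$. Hence the modulus $w$ of this annulus tends to infinity.

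The double of $Y(L_n,\Pi)$ is obtained from the double of $Y(L_n,\beta)$ by filling along the doubled arcs crossing these annuli. These slopes have normalized length $\sqrt{2w}$. Now apply (D2).
\end{proof}

\begin{proof}[Proof of Prop.\ref{cusped}]
Put the drilled metric on the complement of $\alpha$ in the double of $Y(L_n,\Pi)$. It is invariant under the reflection, and unchanged on $Y^0(L_n,\Pi)$. By Lemma \ref{short}, Theorem \ref{HJ} and Mostow rigidity, for large $n$ it is $2$-bilipschitz to the double of $Y(L_n,\beta)$. Restrict this map to one half and lift it to $N_n^g$. By the Morse lemma, each boundary plane of that half goes to within a bounded distance of the geodesic plane with the same limit set.

Composing with $\psi_n$, we obtain a uniformly bilipschitz embedding
$$j_n:Y^0(L_n,\Pi)\longrightarrow N_n'$$
whose image lies within a bounded distance of the convex core. The image has bounded depth in the cusps, because loops in $Y^0(L_n,\Pi)$ homotopic to nontrivial powers of curves of $\beta$ have length at least $\mu$.

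By Lemma \ref{exchange}, we may identify $N_n'-\operatorname{int}I_n$, uniformly, with one fixed manifold $F'\times[0,\infty)$. In it the convex core stays within a bounded distance of $F'\times\{0\}$. So the part of the image of $j_n$ outside $I_n$ lies in a fixed compact set. Add the inner half of $\mathcal C$ to obtain $F'\times(-1,\infty)$. Choose a compactly supported diffeomorphism of this product which does not increase the second coordinate, and which moves the compact set into $F'\times(-1,0)$. It does not depend on $n$.

Composing with this diffeomorphism gives uniformly bilipschitz embeddings of $Y^0(L_n,\Pi)$ into $I_n$, with bounded depth in the cusps of $I_n$. On that part of $I_n$, the hyperbolic metric of $W_{n,m}$, the drilled metric, and the original metric of $N_n$ are uniformly equivalent. By Lemma \ref{inside}, the resulting embeddings into $N_n$ lie in the required homotopy class.
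\end{proof}

\section{Assembling the guts}\label{conclusion}

We return to the notation of the introduction.

\begin{proof}[Proof of Thm.\ref{main}]
Propositions \ref{frames} and \ref{pared} give a map $j$ satisfying (1), with a uniform constant $K_1$.

\smallskip\noindent\emph{Proof of (2).} Lift one component of $j$ to an $H$-equivariant embedding $\U\jmath:\U Y^0\to\Hn$. Call a curve \emph{removed} if its cusp or tube was deleted in forming $Y^0$. Let $\mathcal T$ be the union of the lifted Margulis tubes of $N_L$ about removed curves.

A point of $\partial Y^0$ lies on two noncommuting loops of bounded length, or on a removed curve of bounded length. So the image of the boundary lies within a bounded distance of $\Hull(\Lambda_H)\cup\mathcal T$. The distance to the convex hull of this union has no positive local maximum. Since $Y^0$ is compact, the whole image of $\U\jmath$ lies within a bounded distance of the union.

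Let $x\in\U Y^0$ be at distance more than $R$ from the boundary. The image of $\U\jmath$ contains the ball of radius $R/K_1$ about $\U\jmath(x)$. In $\U Y^0$, nontrivial powers of removed curves move points far from the boundary a long way. So there is a uniform function $\rho(R)\to\infty$ such that the ball of radius $\rho(R)$ about $\U\jmath(x)$ is far from $\mathcal T$, and is disjoint from its translates by nontrivial powers of frames. This ball lies in $\Nb_r\Hull(\Lambda_H)$ for a uniform $r$.

Suppose two distinct points of $Y^0$, both at distance more than $R$ from the boundary, have the same image. By (1) they give distinct lifts of guts, with stabilizers $H$ and $H'$. Put
$$P=H\cap H',\qquad X=\bigl(\Nb_r\Hull(\Lambda_H)\cap\Nb_r\Hull(\Lambda_{H'})\bigr)/P.$$
The set $X$ is compact, and by (G2) it contains an embedded ball of radius $\rho(R)$.

We claim that $\partial X$ has uniformly bounded area. Project the part lying on $\partial\Nb_r\Hull(\Lambda_H)$ to the quotient of that surface by $H$, which has bounded area. At points of depth at most $h_0$, the projection has bounded multiplicity by Lemma \ref{multiplicity}(2). A deeper point lies in a tube whose stabilizer meets both $H$ and $H'$ nontrivially, by Lemma \ref{multiplicity}(1). This is the tube about the axis of $P$. By (G2) its stabilizer in $H$ is $P$, so the projection is injective there. The other part of $\partial X$ is treated in the same way.

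Since $P$ is abelian, $\V(X)\le\operatorname{Area}(\partial X)$ by the isoperimetric inequality used in \cite[Sec.5]{St}. This bounds $R$.

\smallskip\noindent\emph{Proof of (3).} For a disc $D$, take the union of $\Hull(\partial D)$ with all lifted Margulis tubes of $N$ whose axes it contains. Let $\mathcal K_D$ be a neighborhood of the convex hull of this union, of a large uniform radius.

Identify $Y^0$ with the guts, pushed off $\partial M$. The rest of $M$ is the union of a collar of $\partial M$ with interval bundles and solid tori. To the lifted collar of $D$ assign the convex set $\mathcal K_D$. To a lifted interval bundle or solid torus assign the intersection of the sets $\mathcal K_D$ over the adjacent discs. This is nonempty, since it contains the convex hull of the limit set of the piece.

Let $x$ be a point of $\partial\U Y^0$ on one of these pieces. It is moved a bounded distance by a nontrivial element stabilizing each of the relevant discs. So $\U\jmath(x)$ lies in the assigned convex set. Map $\partial M$ to $\partial C_N$ by nearest point retraction. By convexity these maps extend equivariantly, skeleton by skeleton, so that every piece goes into its assigned set.

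The resulting map $M\to N$ has degree one over the interior of $C_N$, because its boundary is the cycle $\partial C_N$. So its image contains $C_N$, which proves (3).
\end{proof}

\begin{proof}[Proof of Cor.\ref{haken}]
If $Q$ is not quasi-Fuchsian, then $S$ is a fiber or a semifiber, by the work of Thurston and Bonahon. In that case $Y$ is empty and $C_Q=Q$, so there is nothing to prove.

Otherwise let $N$ be the union of the covers corresponding to the components of $W$ cut along $S$. It is obtained from the cut manifold by attaching the two halves of $Q$, so it is convex cocompact. The same description shows that, as $3$-chains in $W$,
\begin{equation}\label{chains}
[C_N]=[W]+[C_Q].
\end{equation}
In particular $C_N$ maps onto $W$. Apply Theorem \ref{main} to the components of $N$ and project to $W$.
\end{proof}

\begin{proof}[Proof of Cor.\ref{lengths}]
A homotopy equivalence preserves the guts, by Johannson's theorem \cite{Joh}, and it preserves $\chi(\partial M)$. So for convex cocompact $N'$ the upper bound follows from Theorem \ref{main}(1).

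A geodesic staying at distance $R$ from $\partial Y^0$ lifts to a path whose image is a $K_1$-quasigeodesic on every interval of length $R/K_1^2$. For a uniform $R$ this image is a global quasigeodesic, which gives the lower bound. By the density theorem \cite{BB,BCM}, every $N'$ is an algebraic limit of convex cocompact manifolds. Both inequalities pass to the limit.
\end{proof}

\section{Comparing volumes}\label{volume section}

For a metric $g$ with scalar curvature $R_g$, put $\mathcal E(g)=\int(|R_g|/6)^{3/2}$. This equals the volume if $g$ is hyperbolic. Perelman's computation of the Yamabe invariant \cite[Sec.93]{KL} shows that on a closed hyperbolic manifold $W$,
\begin{equation}\label{perelman}
\mathcal E(g)\ge\V(W)\quad\text{for every metric } g.
\end{equation}
The same holds if $W$ has finite volume and $g$ consists of hyperbolic cusps outside a compact set. Indeed, reverse the construction of Section \ref{drilling} along longer and longer slopes, and pass to the limit on both sides. We also use that drilling a link does not decrease simplicial volume (see \cite[Sec.2]{St}).

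\begin{proof}[Proof of Thm.\ref{volume}]
Take any sequence $N_n$ with $M_n$ acylindrical and $|\chi(\partial M_n)|\le\chi_0$. It suffices to bound the error along a subsequence. Convex core volumes vary continuously, so we may assume the conclusion of Lemma \ref{brooks}. Carry out Section \ref{exchange section} with $L_n=M_n$ and $\Pi=\emptyset$. Put
$$v_n=\V(I_n,g_n),\qquad y_n=\V(Y(M_n,\emptyset)),\qquad y_n'=\V(Y(M_n,\alpha)).$$
Then $y_n=\frac12\SV(DM_n)$ and $y_n\le y_n'$. By Lemma \ref{short} we may apply \eqref{perelman} to the drilled metric on $DM_n-\alpha$, which gives $y_n'\le y_n+o(1)$.

\smallskip\noindent\emph{Step 1: $\V(C_{N_n})-\V(C_{Q_n})=v_n+O(1)$.} The left side is the algebraic volume enclosed in $N_n$ by the inner boundary of $C_{Q_n}$. By (S2), replacing this surface by $p_nf_n$ changes the volume by $O(1)$. Next use the homotopy from $p_nf_n$ to $F_n\cup\alpha_n^*$. Outside $V_n$ it comes from a fixed homotopy in $N_\infty$, and so sweeps out bounded volume.

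In a tube, the volume form has the primitive $\frac12\sinh^2r\,d\theta\wedge dz$, whose norm is at most $\frac12$. Both surfaces have bounded area, as does the track of the homotopy on $\partial V_n$. By Stokes' theorem the algebraic volume swept out in the tubes is bounded too. Finally, passing to the drilled metric changes the volume of $I_n$ by $o(1)$.

\smallskip\noindent\emph{Step 2: $v_n\ge y_n'-O(1)$.} The boundary of $I_n$ is totally geodesic outside a fixed compact part of $\mathcal C$. Change the metric on that compact part, keeping volume and curvature bounded, so that it doubles smoothly. The double is homeomorphic to the double of $Y(M_n,\alpha)$, and has $\mathcal E=2v_n+O(1)$. Now apply \eqref{perelman}.

\smallskip\noindent\emph{Step 3: $v_n\le y_n'+O(1)$.} By Lemma \ref{exchange} and the bound on $\psi_n$, the surfaces $\partial Y(M_n,\alpha)$ stay in a compact subset of the Teichm\"uller space of $F'$. So their markings are represented by uniformly bilipschitz diffeomorphisms with bounded derivatives, which are isometries far out in the cusps.

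Use these to glue $Y(M_n,\alpha)$ to $E_n$ in place of $I_n$, again changing the metric only on a fixed compact part of $\mathcal C$. This gives a metric on $W_n-\alpha_n^*$ with $\mathcal E=y_n'+\V(E_n)+O(1)$. That manifold is hyperbolizable by Theorem \ref{HJ}, and its hyperbolic volume is at least
$$\V(W_n)=v_n+\V(E_n)+o(1).$$
Apply \eqref{perelman} and cancel $\V(E_n)$.

\smallskip
The three steps prove the first statement. In the closed case, the covers of $N$ corresponding to its boundary are two copies of $Q$. So the first statement gives $\V(C_N)=\V(Y)+2\V(C_Q)+O(1)$, and \eqref{chains} completes the proof.
\end{proof}

\end{document}
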